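\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\BB}{\mathbb B}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal M_\Lambda}
\newcommand{\Po}{\mathcal P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Global families of singular Yamabe metrics]{Global families of singular solutions to the fractional Yamabe problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the set of all solutions to the Yamabe problem of order $s\in(0,n/2)$ on the sphere with $k\geq3$ prescribed singular points. The Pohozaev invariants of the ends can have any ratios that satisfy the strict polygon inequalities, and these inequalities are necessary when the points lie on a hypersphere. For given ratios there is a connected family of solutions going from zero to the round sphere. One end can also be prescribed, with no smallness assumption. In the classical case $s=1$, every Fowler solution, including the cylinder, is the asymptotic profile of a solution whose remaining ends have arbitrary positions and ratios. The proofs use moving spheres and degree theory, and involve no gluing.
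\end{abstract}

\maketitle

\section{Introduction and statement of the results}

A conformally flat metric $u^{\frac4{n-2}}|dx|^2$, $n\geq3$, has scalar curvature $n(n-1)$ when
\begin{equation}\label{classical}
-\Delta u=\tfrac{n(n-2)}4\,u^{\frac{n+2}{n-2}}.
\end{equation}
The positive solutions with at most two singular points in $\R^n\cup\{\infty\}$ were classified by Caffarelli, Gidas and Spruck \cite{CGS}. Those which are singular at $0$ and $\infty$ are the \emph{Fowler solutions} $|x|^{-\frac{n-2}2}v(\log|x|)$, where $v$ is a positive periodic solution of an ODE. The minimum of $v$ is called the necksize. It is largest when $v$ is constant, that is, for the cylinder.

Much less is known for $k\geq3$ singular points. Schoen \cite{Schoen} constructed solutions, the simplest of which look like a round sphere with thin ends attached. Mazzeo and Pacard \cite{MP} found others, whose central region is very small. Further examples come from connected sums \cite{MPU2}, from adding thin ends \cite{Byde} and from end-to-end gluing \cite{Ratzkin}. Mazzeo, Pollack and Uhlenbeck \cite{MPU} proved that the moduli space is locally a real analytic variety of formal dimension $k$.

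All these constructions are perturbative: they need some necks to be very thin, or some points to be very close. They give no information on the rest of the moduli space, and it is pointed out in \cite{MP} that different constructions might lead to different components. Ratzkin \cite[Section 8]{Ratzkin} asked for the global structure of the moduli space. He singled out two missing tools, namely bounds on the necksizes and a way to recover a metric from them. His model is the theorem of Gro\ss e-Brauckmann, Kusner and Sullivan \cite{GKS}, which classifies the embedded constant mean curvature surfaces of genus zero with three ends, and shows that their necksizes are governed by triangle inequalities.

In the nonlocal setting one prescribes the fractional curvature associated with the conformal fractional Laplacian, see \cite{CG}. Isolated singularities were studied in \cite{CJSX,JX}, and periodic solutions were found in \cite{DDGW,JX}. Cruz-Bl\'azquez, DelaTorre and Ruiz \cite{CDR} showed that, for $s\in(0,1)$, every solution singular at $0$ and $\infty$ has infinite Morse index, and raised the question of its periodicity. For classification results in this two-point case we refer to \cite{ADORW,Bogo,JLX,Konig}. With more singular points, the available existence results \cite{ADGW,AWY} rely again on gluing.

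Our goal is a global theory for $k\geq3$ points, for the local and nonlocal problems at once. Let $n\geq1$, $0<s<n/2$, and
\[
a=\frac{n-2s}2,\qquad b=\frac{n+2s}2,\qquad p=\frac ba .
\]
Given $\Lambda=\{y_1,\dots,y_k\}\subset\Sph^n$, we consider
\begin{equation}\label{main}
u=G(u^p)\ \text{ in }\Sph^n\setminus\Lambda,\qquad Gf(x)=\int K(x,y)f(y)\,dy,
\end{equation}
where $K(x,y)=c_{n,s}|x-y|^{-2a}$ is normalized by $G1=1$. After stereographic projection, \eqref{main} is the integral form of
\[
(-\Delta)^su=\frac{\Gamma(b)}{\Gamma(a)}\,u^{\frac{n+2s}{n-2s}},
\]
which is \eqref{classical} for $s=1$. We denote by $\M$ the set of positive solutions that are continuous in $\Sph^n\setminus\Lambda$ and unbounded near every $y_j$, with the topology of locally uniform convergence. By \cite{CLO,Li}, the positive solutions without singularities are the bubbles
\[
U_z(y)=\Big(\frac{1-|z|^2}{|y-z|^2}\Big)^a,\qquad z\in\BB,
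\]
where $\BB$ is the unit ball of $\R^{n+1}$, regarded as hyperbolic space.

Each end of $u\in\M$ has a conformally invariant \emph{Pohozaev invariant} $h_j(u)>0$, see \eqref{defh} and Proposition \ref{positive}. For $s=1$ it is an increasing function of the asymptotic necksize. Our first result is a bound on these numbers.

\begin{theorem}\label{polygon}
Let $k\geq3$ and assume that $\Lambda$ lies on a hypersphere, as is always the case if $k\leq n+1$. Then every $u\in\M$ satisfies
\begin{equation}\label{polyineq}
h_j(u)<\sum_{i\neq j}h_i(u),\qquad j=1,\dots,k.
\end{equation}
\end{theorem}

The next theorem is a global converse, valid for any $\Lambda$. Put $m(u)=(h_1,\dots,h_k)/\sum h_j$ and
\[
\Sigma=\Big\{m\in\R^k:\ 0<m_j<\tfrac12,\ \sum m_j=1\Big\},\qquad \M^\circ=\{u\in\M:\ m(u)\in\Sigma\}.
\]
Thus $\M^\circ=\M$ in the situation of Theorem \ref{polygon}. Let $e_j(z)$ be the unit vector at $z\in\BB$ that points towards $y_j$. For $m\in\Sigma$ there is a unique point $z(m)$ with $\sum m_je_j(z(m))=0$, and it depends continuously on $m$. This is the conformal barycenter \cite{DE}, the minimum point of a proper and strictly convex sum of Busemann functions. We define the \emph{amplitude} of $u\in\M^\circ$ by
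\[
A(u)=\ell_{m(u)}(u),\qquad \ell_m(u)=\frac1{|\Sph^n|}\int U_{z(m)}^p\,u .
\]
If $z(m(u))=0$, then $A(u)$ is the mean of $u$ and also of $u^p$. Hence $0<A(u)<1$, by Jensen's inequality and conformal invariance.

\begin{theorem}\label{global}
Let $\Lambda$ be any set of $k\geq3$ points. The map
\[
\Pi=(m,A):\M^\circ\to\Sigma\times(0,1)
\]
is continuous and proper, and some connected component of $\M^\circ$ is mapped onto the whole $k$-dimensional cell $\Sigma\times(0,1)$.

Moreover, for each $m\in\Sigma$ there is a connected set of solutions with $m(u)=m$ on which $A$ takes every value in $(0,1)$. On this set $u\to0$ as $A\to0$, and $u\to U_{z(m)}$ as $A\to1$.
\end{theorem}

The limit $A\to0$ is the degeneration used by Mazzeo and Pacard, and $A\to1$ is the one used by Schoen. They are therefore the two ends of one family.

We can also prescribe one end. Use coordinates in which $\Lambda=\{x_1,\dots,x_{k-1},\infty\}$. Let $\bar v(t)$ be $e^{at}$ times the mean of $u$ on $\{|x|=e^t\}$, and put $\zeta_t(u)=(\bar v(t),\bar v'(t))$. A radial bubble has $\bar v(t)=\cosh^{-a}(t-t_0)$, and its phase curve encloses the region
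\[
D=\{(\alpha,\alpha'):\ \alpha>0,\ E(\alpha,\alpha')<0\},\qquad E(\alpha,\alpha')=\alpha'^2-a^2\alpha^2(1-\alpha^{2/a}).
\]
For $s=1$ this region is filled by the phase curves of the Fowler solutions.

\begin{theorem}\label{oneend}
Let $k\geq3$, let $x_1,\dots,x_{k-1}\in\R^n$ be distinct and let $m_1,\dots,m_{k-1}$ be arbitrary positive numbers. Denote by $\mathcal N$ the set of $u\in\M$ such that $(h_1,\dots,h_{k-1})$ is proportional to $(m_1,\dots,m_{k-1})$.
\begin{enumerate}
\item[(i)] For every compact $D_0\subset D$ there is $T_0$ such that $\zeta_T(\mathcal N)\supset D_0$ for all $T\geq T_0$.
\item[(ii)] On $\mathcal N$, the invariant $h_k$ takes every value in $(0,h_*]$, where $h_*>0$ depends only on $n$ and $s$.
\item[(iii)] If $s=1$, then for every Fowler solution $u_F$, including the cylinder, there is $u\in\mathcal N$ with
\[
u(x)=u_F(x)\big(1+O(|x|^{-1})\big)\quad\text{as }|x|\to\infty.
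\]
\end{enumerate}
\end{theorem}

In (iii) we prescribe $2+(k-2)=k$ parameters, which is the formal dimension of $\M$, and none of them is restricted. As far as we know, the three theorems are new also for $s=1$. We do not prove uniqueness, so these results are a counterpart of the necksize bounds and of the existence part of \cite{GKS}, and not of the full classification.

The proof of Theorem \ref{polygon} is based on the following observation: the Pohozaev integral of a commutator $[X,Y]$ of conformal fields is the Wronskian of the Jacobi fields generated by $X$ and $Y$. When these are odd across the hypersphere, they solve an integral equation with a positive kernel. This allows us to bound the defect in \eqref{polyineq} from below by a Dirichlet energy.

For Theorems \ref{global} and \ref{oneend} we replace each singular point by a smooth source $q_jU_{z_j}^p$, with $z_j\in\BB$ close to $y_j$. The new problem is compact and conformally covariant, and the method of moving spheres gives estimates which are uniform as $z_j\to y_j$. The role of $h_j$ is played by the force that the solution exerts on the source. We prescribe the ratios of these forces and compute a Leray--Schauder degree at amplitude zero. The main difficulty is to show that the singularities do not disappear in the limit. No linearized operator on a singular solution has to be inverted, so the infinite Morse index causes no trouble.

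Section 2 contains the basic estimates and the proof of Theorem \ref{polygon}. The degree argument for Theorem \ref{global} is carried out in Section 3, and Theorem \ref{oneend} is proved in Section 4.

\section{Proof of Theorem \ref{polygon}}

We begin with some conventions. A conformal map $\varphi$ acts on functions such as $u$ by $|\varphi'|^a\,u\circ\varphi$, and on densities such as $u^p$ by the same formula with $b$ in place of $a$. The operator $G$ commutes with these actions. We pass in this way between $\Sph^n$ and $\R^n$ without changing notation. In flat coordinates $\BB$ is the upper half-space, and
\[
U_z(x)=\Big(\frac{2\e}{\e^2+|x-\xi|^2}\Big)^a\quad\text{for }z=(\xi,\e).
\]
Coordinates \emph{centered at} $y$ are those given by the projection from $-y$.

Given a finite set $Z\subset\overline\BB$ and numbers $\lambda,q_z\geq0$, we consider the more general equation
\begin{equation}\label{source}
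w=Gf,\qquad f=\lambda w^p+\sum_{z\in Z\cap\BB}q_zU_z^p .
\end{equation}
Solutions are positive and continuous in $\Sph^n\setminus Z$. By the usual bootstrap for Riesz potentials, they are smooth wherever they are locally bounded. A point $z\in Z$ is \emph{active} if $z\in\BB$ and $q_z>0$, or if $z\in\Sph^n$ and $w$ is unbounded near $z$.

For an open round ball $B\subset\Sph^n$, let $w^B$ be the Kelvin transform of $w$ in $\partial B$. Let $\widehat B$ be the union of $B$ with the open hyperbolic half-space that it bounds.

\begin{definition}
We say that $w$ is adapted to $Z$ if $w\leq w^B$ in $B$ whenever $\widehat B\cap Z=\emptyset$.
\end{definition}

The next two lemmas are versions, with sources, of well-known arguments, see \cite{Li,Pollack,CJSX}.

\begin{lemma}\label{spheres}
Let $w$ solve \eqref{source} and have at least one active point. If $\widehat B$ contains no active point, then $w\leq w^B$ in $B$. The inequality is strict if some active point lies outside the closure of $\widehat B$.
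\end{lemma}

\begin{proof}
Take coordinates with $B=B_1(0)$ and write $w_r=w^{B_r}$. In $B_r$ we have
\begin{equation}\label{kelvin}
w_r-w=\lambda\int_{B_r}K_r(\cdot,y)\,(w_r^p-w^p)(y)\,dy+\sum q_z\big(U_z^{B_r}-U_z\big),
\end{equation}
where $K_r(\cdot,y)=K(\cdot,y)-K(\cdot,y)^{B_r}$ satisfies $0<K_r\leq K$. Also $U_z^{B_r}>U_z$ in $B_r$ if $|z|>r$.

Fix $r_0<1$. For $r\leq r_0$ the bounded function $\phi=(w-w_r)^+1_{B_r}$ satisfies $\phi\leq CG\phi$. So it vanishes as soon as the measure of $\{\phi>0\}$ is less than a fixed constant. This is the case for small $r$.

If $w\leq w_r$ in $B_r$, then \eqref{kelvin} makes the inequality strict. Indeed, an active source gives a positive term, and a singular point forces $\lambda>0$ and $w_r\not\equiv w$. Hence $\{\phi>0\}$ has small measure for nearby radii. By continuation, $w\leq w_r$ in $B_r$ for all $r\leq1$. The same reasoning gives the strict inequality at $r=1$.
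\end{proof}

Suppose that $w\leq w^B$ in a Euclidean ball $B$ of radius $R\in(0,\infty]$ with outer normal $\nu$. Comparing normal derivatives, we get
\begin{equation}\label{normal}
\partial_\nu w\geq-\frac aR\,w\quad\text{at the regular points of }\partial B.
\end{equation}
Note also that a function adapted to a subset of a hypersphere is symmetric with respect to it. In particular, a function adapted to $\{0,\infty\}$ is radial.

\begin{lemma}\label{estimates}
Let $w$ solve \eqref{source} and be adapted to $Z$.
\begin{enumerate}
\item[(i)] On $\Sph^n$ we have $|\nabla\log w|\leq C/d$ and $\lambda w^{p-1}\leq Cd^{-2s}$, where $d$ is the Euclidean distance to $Z$ and $C=C(n,s)$.
\item[(ii)] Suppose that, in flat coordinates, the only point of $Z$ with $|z|<\rho_0$ is $(0,\e)$, $\e\geq0$. Then, for $0<|x|=|x'|\leq\rho_0/10$ and for unit vectors $\nu\perp x$,
\[
|\partial_\nu\log w(x)|\leq C,\qquad w(x)\leq(1+C|x|)\,w(x'),\qquad C=C(n,s,\rho_0).
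\]
\end{enumerate}
\end{lemma}

\begin{proof}
The gradient bound follows from \eqref{normal} with $R=cd$. Thus $w$ is comparable to $w(y)$ on a ball of radius $cd(y)$ around $y$, and the equation gives $w(y)\geq c\lambda d(y)^{2s}w(y)^p$. This proves (i).

Let $R=\rho_0/4$. The first bound in (ii) is \eqref{normal} for the balls $B_R(x\pm R\nu)$, and it implies the second one if $n\geq2$. If $n=1$, the ball $B_R(Rx/|x|)$ gives $w(x)\leq\theta^{2a}w(-\theta x)$ with $\theta=R/(R-|x|)$, and we conclude by (i).
\end{proof}

We now introduce the Pohozaev integrals. A conformal vector field $X$ acts on functions by
\[
\delta_Xw=X\cdot\nabla w+\tfrac an(\dv X)\,w,\qquad\text{so that}\quad w^p\delta_Xw=\tfrac an\dv(w^{p+1}X).
\]
On densities it acts by $\delta_X'=-\delta_X^*$, and $\delta_XG=G\delta_X'$. Hence the kernel $K_X$, obtained by applying $\delta_X$ to the first variable of $K$, is antisymmetric. For $\eta$ smooth and locally constant near $Z\cap\Sph^n$, we define
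\begin{align*}
\mathcal B(f;\eta,X)&=\frac12\iint(\eta(x)-\eta(y))K_X(x,y)f(x)f(y)\,dx\,dy,\\
\Po(w;\eta,X)&=\mathcal B(f;\eta,X)+\frac{\lambda a}n\int w^{p+1}X\cdot\nabla\eta .
\end{align*}
The double integral converges absolutely, since $(\eta(x)-\eta(y))K_X=O(|x-y|^{-2a})$. By antisymmetry,
\begin{equation}\label{inout}
\mathcal B(f;\eta,X)=\int\eta f\,\delta_XG\big((1-\eta)f\big)
\end{equation}
if $\eta$ equals $0$ or $1$ near each singular point. If $\eta$ vanishes near all of them, then $\mathcal B=\int\eta f\,\delta_Xw$, and therefore
\begin{equation}\label{poho}
\Po(w;\eta,X)=\sum q_z\int\eta\,U_z^p\,\delta_Xw .
\end{equation}

Let $u$ solve \eqref{main}, and let $\eta_j$ be equal to $1$ near $y_j$ and to $0$ near the rest of $\Lambda$. By \eqref{poho}, $\Po_j(X):=\Po(u;\eta_j,X)$ does not depend on the choice of $\eta_j$, and it vanishes if $u$ is bounded near $y_j$. Since $\Po(u;1,X)=0$, we also have
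\begin{equation}\label{balance}
\sum_j\Po_j(X)=0.
\end{equation}
We define
\begin{equation}\label{defh}
h_j(u)=\Po_j(X_j),\qquad X_j(x)=x\ \text{ in coordinates centered at }y_j.
\end{equation}

For a source the corresponding quantity is a force. Put $\widetilde w(z)=\int U_z^pw$, and let $\widehat X$ be the Killing field of $\BB$ that extends $X$. We set
\[
F_z(X)=q_z\int U_z^p\,\delta_Xw=q_z\big\langle\nabla\widetilde w(z),\widehat X(z)\big\rangle .
\]
If $Z\subset\BB$, then \eqref{poho} with $\eta=1$ gives
\begin{equation}\label{balance2}
\sum_zF_z(X)=0.
\end{equation}

\begin{lemma}\label{compact}
Let $w_l$ solve \eqref{source} with data $Z_l$, $\lambda_l\to\lambda$, and be adapted to $Z_l$. Assume that every neighborhood of a finite set $\Lambda\subset\Sph^n$ contains $Z_l$ for large $l$. If $\lambda=0$, assume also that $\inf_{\Sph^n}w_l$ is bounded. Then a subsequence converges in $L^1(\Sph^n)\cap C^1_{loc}(\Sph^n\setminus\Lambda)$ to a function $w\geq0$, adapted to $\Lambda$, with
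\[
w=Gf,\qquad f=\lambda w^p+\mu .
\]
Here $\mu\geq0$ is a measure on $\Lambda$, which vanishes if $\lambda>0$. Moreover $f_l\rightharpoonup f$ as measures, and $\Po(w_l;\eta_j,X)\to\Po(w;\eta_j,X)$. If only one point $z_l\in Z_l$ is close to $y_j$, and $z_l\in\BB$, then $F_{z_l}(X)$ has the same limit.
\end{lemma}

\begin{proof}
By Lemma \ref{estimates}, $\inf w_l$ is bounded also when $\lambda>0$. Hence $\int w_l=\int f_l\leq C\inf w_l\leq C$. By the gradient bound, $w_l$ is bounded in $C^1_{loc}(\Sph^n\setminus\Lambda)$.

We have $\int U_z^p\asymp(1-|z|)^a$, whereas $U_z^p=O((1-|z|)^b)$ in $C^1$ away from $z$. So the sum of the sources close to $y_j$ tends to zero in $C^1_{loc}(\Sph^n\setminus\{y_j\})$. The equation now bounds $w_l$ in $C^{1,\alpha}_{loc}$ for some $\alpha>0$. Since $G$ is compact from measures to $L^1$, we can pass to the limit. If $\lambda>0$, then $w\leq C\dist(\cdot,\Lambda)^{-a}$, which forces $\mu=0$.

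The kernel $(\eta_j(x)-\eta_j(y))K_X(x,y)$ is continuous off the diagonal, is weakly singular on it, and vanishes near the points $(y_i,y_i)$. This gives the convergence of $\Po$. Finally, by \eqref{poho}, $\Po(w_l;\eta_j,X)-F_{z_l}(X)=\int g_l\,\delta_Xw_l$, where $g_l\to0$ in $C^1(\Sph^n)$. We conclude by integrating by parts.
\end{proof}

One case will appear twice. If $\lambda=0$, $\Lambda=\{0,\infty\}$ and $\zeta_0(w)=(1,0)$, then $w=\frac12(1+|x|^{-2a})$. For a cutoff $\eta$ around the origin we get
\begin{equation}\label{neck}
\Po(w;\eta,x)=\tfrac a2\,\mu(\{0\})>0.
\end{equation}

We come to the identity announced in the introduction. Assume that $\Lambda\subset\{x_n=0\}\cup\{\infty\}$, so that any $u\in\M$ is even in $x_n$. Let $\bar y$ be the reflection of $y$, and let $H=\{x_n>0\}$. The kernel $K^-(x,y)=K(x,y)-K(x,\bar y)$ is positive on $H\times H$. We call $X$ \emph{odd} if the reflection sends it to $-X$, and we write $\Phi_X=pu^{p-1}\delta_Xu$.

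\begin{lemma}\label{wronskian}
Let $X,Y$ be odd conformal fields. Then
\begin{equation}\label{jacobi}
\delta_Xu(x)=\int_HK^-(x,y)\Phi_X(y)\,dy,\qquad x\in H.
\end{equation}
Moreover, if $\eta$ is bounded, measurable and locally constant near $\Lambda$, then
\begin{multline}\label{wr}
\iint_{H\times H}(\eta(x)-\eta(y))K^-(x,y)\big[\Phi_X(x)\Phi_Y(y)-\Phi_Y(x)\Phi_X(y)\big]\,dx\,dy\\
=-\sum_j\eta(y_j)\,\Po_j([X,Y]).
\end{multline}
\end{lemma}

\begin{proof}
We work on the sphere, with $d=\dist(\cdot,\Lambda)$. Let $f_r$ be the product of $u^p$ with a standard even cutoff which removes the balls of radius $r$ around $\Lambda$, and put $u_r=Gf_r$. Then $|\delta_X'f_r|\leq Cd^{-b-1}$. On the other hand, $K^-(x,y)\leq Cd(x)d(y)$ when $|x-y|$ is bounded below. Since $d^{-b}$ is integrable, all the limits as $r\to0$ below are justified by dominated convergence. In particular, $\delta_Xu_r=G\delta_X'f_r$ yields \eqref{jacobi}.

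Let first $\eta$ be smooth and even. Integrating by parts,
\begin{multline*}
\int\eta\,\big(\delta_X'f_r\,\delta_Yu_r-\delta_Y'f_r\,\delta_Xu_r\big)\\
=-\mathcal B(f_r;\eta,[X,Y])-\int f_r\big((X\eta)\,\delta_Yu_r-(Y\eta)\,\delta_Xu_r\big).
\end{multline*}
After symmetrization in $x$ and $y$, the left-hand side converges to that of \eqref{wr}. The last integral converges to
\[
\frac an\int\big((X\eta)\dv(u^{p+1}Y)-(Y\eta)\dv(u^{p+1}X)\big)=\frac an\int u^{p+1}\,[X,Y]\eta .
\]
This proves \eqref{wr} for smooth $\eta$. It remains to consider a bounded $\eta$ that vanishes near $\Lambda$. In that case, by \eqref{jacobi}, the left-hand side of \eqref{wr} equals $2\int_H\eta\,(\Phi_X\delta_Yu-\Phi_Y\delta_Xu)=0$.
\end{proof}

The two-sided bound in the next proposition is known \cite{KMPS,CJSX,JX}, and Step 2 follows the scheme of those papers. What we need is the sign of $h_j$, which we obtain without using any classification of radial solutions.

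\begin{proposition}\label{positive}
Let $u\in\M$. Then $u\asymp\dist(\cdot,\Lambda)^{-a}$ and $h_j(u)>0$ for every $j$. Moreover, $h_j(u)=\Po_j(X)$ for every conformal field $X$ that agrees with $X_j$ to first order at $y_j$. In particular, $h_j$ is conformally invariant.
\end{proposition}

\begin{proof}
{\bf Step 1:} If $u=|x|^{-a}v(\log|x|)$ with $0<c\leq v\leq C$, then the invariant $h$ at the origin is positive.

Take $X=-e_n$ and $Y=2x_nx-|x|^2e_n$, so that $[X,Y]=-2x$. With $t=\log|x|$ and $\alpha_\pm=av\pm v'$,
\[
\delta_Xu=x_n|x|^{-a-2}\alpha_-(t),\qquad \delta_Yu=x_n|x|^{-a}\alpha_+(t).
\]
For $s=1$ these Jacobi fields appear in \cite[Section 2]{MPU}. By \eqref{normal} for half-spaces, applied to $u$ and to its Kelvin transform, we have $0\leq\alpha_\pm\leq2aC$. For a large fixed $L$, $\int_t^{t+L}\alpha_\pm\geq aLc-C\geq1$. Then \eqref{jacobi} and scaling give $\inf\alpha_\pm>0$.

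Hence $\psi=\Phi_Y/\Phi_X\asymp|x|^2$, and we can take $\eta=1_{\{\psi<1\}}$ in \eqref{wr}:
\[
2h=\iint_{H\times H}K^-(x,y)\Phi_X(x)\Phi_X(y)\,(\eta(x)-\eta(y))(\psi(y)-\psi(x))\,dx\,dy>0.
\]

\medskip
{\bf Step 2:} The general case.

Use coordinates centered at $y_j$. Lemma \ref{compact} applies to the rescalings $r^au(rx)$, $r\to0$, with limit set $\{0,\infty\}$. If $X$ is as in the statement, then $r^{-1}X(rx)\to x$. So $\Po_j(X)$ and $h_j(u)$ are both equal to the invariant at the origin of any limit.

By Step 1 and Lemma \ref{estimates}, it remains to show that $\liminf_{t\to-\infty}\bar v(t)>0$. If this fails, there are two possibilities.

The first is that $\bar v$ has local minima $t_l\to-\infty$ with $A_l=\bar v(t_l)\to0$. We rescale by $r=e^{t_l}$ and divide by $A_l$. By Lemma \ref{compact} and \eqref{neck}, $h_j(u)/A_l^2$ has a finite positive limit, which is absurd.

The second is that $\bar v\to0$, so that $u^{p-1}=o(|x|^{-2s})$. In a small ball $B_\rho$ write $u=\mathcal Lu+g$, where $g$ is bounded and $\mathcal L\phi=G(1_{B_\rho}u^{p-1}\phi)$. Recall that $G(|x|^{-2s-\gamma})=C_\gamma|x|^{-\gamma}$ for $0<\gamma<2a$. Fix $0<\gamma<\min\{a,2s/p\}$. For small $\rho$, the operator $\mathcal L$ is a contraction for both norms $\sup_{B_\rho}|x|^a|\phi|$ and $\sup_{B_\rho}|x|^\gamma|\phi|$. Thus $u=\sum_i\mathcal L^ig=O(|x|^{-\gamma})$. But then $u=G(u^p)$ is bounded near $0$, a contradiction.
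\end{proof}

\begin{proof}[\textbf{Conclusion of the Proof of Theorem \ref{polygon}}]
We may assume that $j=k$, $y_k=\infty$, and that the other points $\xi_1,\dots,\xi_{k-1}$ lie in $\partial H=\R^{n-1}$. Note that $n\geq2$. Regard each $\xi_j$ as a constant vector field. Then \eqref{balance} with $X=x$ reads
\begin{equation}\label{defect}
\sum_{j<k}h_j-h_k=-\sum_{j<k}\Po_j(\xi_j).
\end{equation}

Take $X=-e_n$ and $Y_i=x_ne_i-x_ie_n$ for $i<n$, so that $[X,Y_i]=-e_i$. By \eqref{normal} for half-spaces, $\partial_\nu u(x)\geq0$ whenever $\nu\cdot(\xi_j-x)\geq0$ for all $j<k$. In other words, $\nabla u(x)$ belongs to the convex cone generated by the vectors $\xi_j-x$. Hence $\Phi:=\Phi_X\geq0$ in $H$, and $\Phi>0$ by \eqref{jacobi}.

Define $\psi:H\to\R^{n-1}$ by
\[
\psi_i=\frac{\Phi_{Y_i}}\Phi=x_i-x_n\frac{\partial_iu}{\partial_nu}.
\]
This is the point where the ray from $x$ in the direction of $\nabla u(x)$ meets $\partial H$. It lies in the convex hull of the $\xi_j$, so $\psi$ is bounded.

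Set $\xi_k=0$. Let $\psi^r$ be equal to $\xi_j$ on the spherical ball of radius $r$ around $y_j$, for $1\leq j\leq k$, and equal to $\psi$ elsewhere. We apply \eqref{wr} with $Y=Y_i$, $\eta=\psi_i^r$ and add over $i$. By \eqref{defect},
\begin{equation}\label{energy}
\sum_{j<k}h_j-h_k=\iint_{H\times H}(\psi(x)-\psi(y))\cdot(\psi^r(x)-\psi^r(y))\,d\omega,
\end{equation}
where $d\omega=K^-(x,y)\Phi(x)\Phi(y)\,dx\,dy$.

We claim that the integrand has an $\omega$-integrable lower bound independent of $r$. Fix small disjoint neighborhoods $N_j\Supset N_j'$ of the points $y_j$. If neither $x$ nor $y$ is in $\bigcup N_j'$, the integrand is nonnegative. The pairs with one point in $N_j'$ and the other outside $N_j$ have finite measure, as in the proof of Lemma \ref{wronskian}, and the integrand is bounded. On $N_j\times N_j$ it is at least $-2|\psi(x)-\xi_j||\psi(y)-\xi_j|$.

For $j<k$, the components of $(\psi-\xi_j)\,\delta_Xu$ are derivatives of $u$ along rotations around $\xi_j$. So Lemma \ref{estimates} gives
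\[
\Phi\,|\psi-\xi_j|\leq C|x-\xi_j|^{1-b}\ \text{ in }N_j\quad(j<k),\qquad \Phi\,|\psi|\leq C|x|^{-1-b}\ \text{ in }N_k .
\]
These functions belong to $L^{n/b}(N_j)$, and the claim follows from the Hardy--Littlewood--Sobolev inequality.

By Fatou's lemma in \eqref{energy},
\[
\sum_{j<k}h_j-h_k\geq\iint_{H\times H}|\psi(x)-\psi(y)|^2\,d\omega .
\]
If $\psi$ were constant, $u$ would be radial around that point. This is impossible, since $u$ has at least two isolated singularities in $\R^n$.
\end{proof}

\section{Proof of Theorem \ref{global}}

For small $\e>0$ we consider \eqref{source} with
\[
Z_\e=\{z_1,\dots,z_k\},\qquad z_j=(0,\e)\ \text{ in coordinates centered at }y_j .
\]
We abbreviate $U_j$, $q_j$, $F_j$ accordingly, and we introduce the linear functionals
\[
\kappa_j(w)=\int U_j^p\,\delta_{X_j}w,\qquad\text{so that}\quad F_j(X_j)=q_j\kappa_j(w).
\]
Let $z\in\BB\cap\partial\widehat B$, and let $\nu$ be the outer unit normal of $\widehat B$ at $z$. The density $\partial_\nu U_z^p$ is odd under the inversion in $\partial B$ and negative in $B$. Hence
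\begin{equation}\label{hopf}
\partial_\nu\widetilde w(z)=\int_B|\partial_\nu U_z^p|\,(w^B-w).
\end{equation}
Taking $B=B_\e(0)$ and using Lemma \ref{spheres}, we obtain for solutions that
\begin{equation}\label{kappa}
\kappa_j(w)>0\quad\text{if }q_i>0\text{ for some }i\neq j .
\end{equation}
If instead $z_j$ is the only active point, then $w$ is invariant under all reflections that fix $z_j$. In that case $w$ is a multiple of $U_j$ and $\kappa_j(w)=0$.

The following lemma shows that the singularities can only disappear at amplitude $0$ or $1$. It says that the balancing condition of \cite{Schoen} is necessary.

\begin{lemma}\label{bubble}
Let $u_l$ be either elements of $\M$, or solutions of \eqref{source} with $\lambda=1$, $Z=Z_{\e_l}$, $\e_l\to0$ and all $q_j>0$. In the first case put $F_j=\Po_j$ and $\e_l=q_j=0$. Assume that $u_l\to U_z$ locally uniformly in $\Sph^n\setminus\Lambda$, and that
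\[
F_j(X_j)\Big/\sum_iF_i(X_i)\to m_j,\qquad m\in\Sigma .
\]
Then $z=z(m)$.
\end{lemma}

\begin{proof}
We omit the index $l$. It suffices to prove that, for each $j$ and $X$,
\begin{equation}\label{claim}
F_j(X)=\mu\,\big(\delta_XU_z(0)+o(1)\big)
\end{equation}
in coordinates centered at $y_j$, with numbers $\mu>0$ that do not depend on $X$. Indeed, \eqref{claim} gives
\[
\frac{F_j(X)}{F_j(X_j)}\to\frac{\delta_XU_z(0)}{aU_z(0)}=-\big\langle e_j(z),\widehat X(z)\big\rangle .
\]
Then \eqref{balance} or \eqref{balance2} implies $\sum m_je_j(z)=0$.

\medskip
{\bf Step 1:} Decomposition.

Let $\chi_r=\chi(\cdot/r)$, where $0\leq\chi\leq1$ is a radial cutoff equal to $1$ in $B_1$ and to $0$ outside $B_2$. Fix a small $\rho_1>0$, put $L=2\sup_{\R^n}U_z$, and let
\[
r=\sup\{|x|:\ |x|\leq\rho_1,\ u(x)\geq L\},
\]
with $r=0$ if the set is empty. Then $r\to0$. If $r\leq\e$, we take $\eta=0$, and Lemma \ref{estimates} gives $u\leq C$ in $B_{\rho_1}$. If $r>\e$, we take $\eta=\chi_r$, and we have $u\leq C$ for $r/2\leq|x|\leq\rho_1$.

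For a small fixed $\rho$ we split $f=f_1+f_2+f_3$, where
\[
f_1=\eta u^p+q_jU_j^p,\qquad f_2=(\chi_\rho-\eta)u^p,\qquad f_3=(1-\chi_\rho)u^p+\sum_{i\neq j}q_iU_i^p .
\]
Let $\mu=\int_{\R^n}f_1>0$. Then $q_j\e^a\leq C\mu$ and $0\leq f_2\leq C$. Here and below, $C$ does not depend on $\rho$. We have
\begin{equation}\label{split}
F_j(X)=\int f_1\,\delta_XG(f_2+f_3)+\frac an\int u^{p+1}X\cdot\nabla\eta .
\end{equation}
For $u\in\M$ this is \eqref{inout}. In the other case it follows from the definition of $F_j$ and from $\int f_1\delta_XGf_1=0$.

By Lemma \ref{compact}, $Gf_3\to G((1-\chi_\rho)U_z^p)$ in $C^1(B_{\rho/2})$. At the origin, the value and the gradient of this limit differ from those of $U_z$ by $O(\rho^{2s})$. The measures $f_1/\mu$ concentrate at the origin. The part of $q_jU_j^p$ away from the origin contributes $O_\rho(q_j\e^b)=o(\mu)$, as one sees by integrating by parts on the sphere. Therefore
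\begin{equation}\label{leading}
\int f_1\,\delta_XGf_3=\mu\,\big(\delta_XU_z(0)+O(\rho^{2s})+o(1)\big).
\end{equation}

\medskip
{\bf Step 2:} If $r>\e$, then $\mu\geq cr^{2a}$.

Take $x$ with $|x|=r$ and $u(x)=L$. For $\rho$ small and $l$ large,
\[
G(f_2+f_3)(x)\leq U_z(0)+C\rho^{2s}+o(1)\leq\tfrac34L .
\]
Hence $L/4\leq Gf_1(x)\leq C\mu r^{-2a}+Cr^{2s}$, which proves the assertion. In particular $r^n=o(\mu)$ and $\int_{B_{2r}}u^p\leq2\mu$.

\medskip
{\bf Step 3:} The remaining terms of \eqref{split}.

Write $X=X(0)+X'$, where $X'=O(|x|)$. In each term, the constant field $X(0)$ produces a factor which is odd under $x\mapsto-x$. By Lemma \ref{estimates}, $u(-x)=(1+O(|x|))u(x)$. So this part gains one power of the distance to the origin, just as $X'$ does. In this way we get
\[
\int u^{p+1}X\cdot\nabla\eta=O(r^n)=o(\mu)\quad\text{if }r>\e,
\]
and
\[
\Big|q_j\int U_j^p\,\delta_XGf_2\Big|=\Big|q_j\int f_2\,\delta_XU_j\Big|\leq Cq_j\int_{B_{2\rho}}U_j\leq C\mu\rho^{2s}.
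\]
The last term is $\int\eta u^p\delta_XGf_2=\mathcal B(\chi_\rho u^p;\eta,X)$. Using the symmetry $(x,y)\mapsto(-x,-y)$, we bound it by
\[
C\iint_{B_{2\rho}\times B_{2\rho}}|\eta(x)-\eta(y)|\,\frac{|x|+|y|}{|x-y|^{2a+1}}\,u^p(x)u^p(y)\,dx\,dy .
\]
Now $|\eta(x)-\eta(y)|(|x|+|y|)\leq C|x-y|$. Where the integrand is not zero, one point lies in $B_{2r}$ and the other lies outside $B_r$, where $u\leq C$. So this term is at most $C\mu\rho^{2s}$ as well. Together with \eqref{leading}, these bounds give \eqref{claim}, by letting $l\to\infty$ and then $\rho\to0$.
\end{proof}

We will use the continuation theorem of Leray and Schauder \cite{LS} in the following form. Let $I$ be a compact interval, $\mathcal E$ a Banach space and $\mathcal O\subset I\times\mathcal E$ an open set. Let $\mathcal T:\mathcal O\to\mathcal E$ be continuous and locally compact, and assume that $\{(\tau,w)\in\mathcal O:\mathcal T_\tau w=w\}$ is compact. Then the fixed point index of $\mathcal T_\tau$ does not depend on $\tau$. If it is not zero, every compact subinterval of $I$ is the projection of a continuum (a compact connected set) of fixed points.

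\begin{proposition}\label{degree}
Let $(m(\tau),A(\tau))\in\Sigma\times[0,1)$, $\tau\in I$, be a continuous path that starts with $A=0$. For all small $\e$, every compact subinterval of $I$ is the projection of a continuum of pairs $(\tau,w)\in I\times C^1(\Sph^n)$ such that
\begin{equation}\label{system}
w=A^{p-1}G(w^p)+\sum_jq_jU_j,\qquad \ell_m(w)=1,\qquad q_j\kappa_j(w)=c\,m_j
\end{equation}
for some $c,q_1,\dots,q_k>0$.
\end{proposition}

\begin{proof}
Define
\[
\mathcal T_\tau w=A^{p-1}G(w^p)+c\sum_j\frac{m_j}{\kappa_j(w)}\,U_j,
\]
where $c=c(\tau,w)$ is determined by $\ell_m(\mathcal T_\tau w)=1$. The domain $\mathcal O$ is given by $w>0$, $\kappa_j(w)>0$ for all $j$, and $c>0$. The fixed points are the solutions of \eqref{system}.

\medskip
{\bf Step 1:} For small $\e$ the set of fixed points is compact.

Let $\e$ be fixed. By Lemma \ref{estimates} and $\ell_m(w)=1$, the fixed points are bounded in $C^1$ and bounded away from zero, and the $q_j$ are bounded. Since $G$ is compact on $C^1$, any sequence of them has a convergent subsequence. If two of the limiting $q_j$ are positive, the limit belongs to $\mathcal O$ by \eqref{kappa}. Otherwise, either the limit $w$ is a multiple of some $U_j$, or $q=0$ and $Aw$ is a bubble. In both cases $w$ is a multiple of a bubble $U_z$. Assume that this happens for a sequence $\e\to0$.

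At a fixed point consider the vectors $V_j=c^{-1}q_j\nabla\widetilde w(z_j)$. Their component along the unit vector $\widehat X_j(z_j)$ is $m_j$. Let $\nu$ be a unit vector at $z_j$ whose angle with $\widehat X_j(z_j)$ is at most $\frac\pi2-\sqrt\e$. The half-space with outer normal $\nu$ at $z_j$ lies within Euclidean distance $C\sqrt\e$ of $y_j$, so it contains no source. By \eqref{hopf}, $\langle V_j,\nu\rangle\geq0$. Hence the angle between $V_j$ and $\widehat X_j(z_j)$ is at most $\sqrt\e$, and
\[
|V_j|=m_j(1+O(\e)),\qquad \sum_j\big\langle V_j,\widehat X(z_j)\big\rangle=0\quad\text{for all }X,
\]
the second relation being \eqref{balance2}.

Both relations persist when the fixed points converge to a multiple of $U_z$. In this limit $V_j$ points towards $z$ if $z_j\neq z$, by symmetry and \eqref{hopf}. The tangential component of a Killing field is constant along a geodesic, so
\begin{equation}\label{discrete}
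\sum_j|V_j|\,e_j'=0\quad\text{in }T_z\BB .
\end{equation}
Here $e_j'$ is a unit vector, which points towards $z_j$ if $z_j\neq z$.

Now let $\e\to0$, along a subsequence for which $\tau$ and $z\in\overline\BB$ converge. If $z$ tends to a point $y\in\Sph^n$, the vectors $e_j'$ with $y_j\neq y$ differ from each other by $o(1)$. Then \eqref{discrete} contradicts $m_j<1/2$. So $z$ stays in a compact subset of $\BB$, and \eqref{discrete} gives $z\to z(m)$. In particular $z\notin Z_\e$, so $Aw=U_z$. But then $A=\ell_m(U_z)\to1$, which is a contradiction.

\medskip
{\bf Step 2:} At $A=0$ the index is $\pm1$.

In this case $w=\sum q_jU_j$. The matrix $M_{ij}=\kappa_i(U_j)$ has zero diagonal and positive entries off the diagonal. It is symmetric, because an orthogonal reflection exchanges $z_i$ and $z_j$. The last equations of \eqref{system} become
\begin{equation}\label{linear}
q_i\sum_jM_{ij}q_j=c\,m_i,
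\end{equation}
a form of the balancing condition of \cite{MP}. For $q_i=\sqrt c\,e^{t_i}$, they say that $t$ is a critical point of
\[
\Psi(t)=\sum_{i<j}M_{ij}e^{t_i+t_j}-\sum_im_it_i .
\]
Since $k\geq3$, the Hessian of $\Psi$ is positive definite. If $t\neq0$ and $t_i+t_j\leq0$ for all $i\neq j$, then $\sum m_it_i<0$, because $m\in\Sigma$. Thus $\Psi$ is coercive and has exactly one critical point. The condition $\ell_m(w)=1$ then determines $c$, so there is a unique fixed point $w$.

Suppose that $\dot w=D\mathcal T(w)\dot w$. Then $\dot w=\sum\dot q_jU_j$, where $\dot q$ solves the linearization of \eqref{linear} for some $\dot c$. Since the Hessian of $\Psi$ is invertible, $\dot q$ is a multiple of $q$. As $\ell_m(\dot w)=0$, we get $\dot w=0$. So the fixed point is nondegenerate, and the continuation theorem applies.
\end{proof}

\begin{proof}[\textbf{Conclusion of the Proof of Theorem \ref{global}}]
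The continuity of $\Pi$ follows from Lemma \ref{compact}. Let $(m_l,A_l)\to(m,A)\in\Sigma\times(0,1)$. Consider either $u_l\in\Pi^{-1}(m_l,A_l)$, or $u_l=A_lw_l$, where $w_l$ solves \eqref{system} with these parameters and $\e_l\to0$. We claim that a subsequence converges to an element of $\Pi^{-1}(m,A)$.

By Lemma \ref{compact}, a subsequence converges to a solution $u$ of \eqref{main} with $\ell_m(u)=A$ and $h_j(u)=cm_j$ for some $c\geq0$. If $c=0$, then $u$ has no singular point, by Proposition \ref{positive}, so it is a bubble. Lemma \ref{bubble} gives $u=U_{z(m)}$, and hence $A=1$, a contradiction. So $c>0$, and $u$ is singular at every $y_j$. This proves the claim. In particular, $\Pi$ is proper.

Let now $\gamma:[0,\infty)\to\Sigma\times(0,1)$ be continuous, and let $N>0$. We extend $\gamma|_{[0,N]}$ backwards by a segment that starts at $A=0$, and apply Proposition \ref{degree}. The continua so obtained over $[0,N]$, multiplied by $A$, have a Hausdorff limit along a sequence $\e\to0$. By the claim, this limit is a continuum in the compact set
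\[
\mathcal Z_N=\{(\tau,u):\ 0\leq\tau\leq N,\ \Pi(u)=\gamma(\tau)\},
\]
and it joins $\tau=0$ to $\tau=N$.

The points $(0,u)$ whose component in $\mathcal Z_N$ reaches $\tau=N$ therefore form a nonempty compact set. These sets decrease with $N$, so they have a common point. The union of its components gives a connected subset of $\M^\circ$ whose image under $\Pi$ is $\gamma([0,\infty))$. It remains to choose $\gamma$ with image $\Sigma\times(0,1)$, or with image $\{m\}\times(0,1)$.

Finally, fix $m$ and move $z(m)$ to the origin. By Lemma \ref{compact}, any limit as $A\to0$ or $A\to1$ is a nonnegative solution with mean $0$ or $1$. In the first case it vanishes. In the second it equals $1=U_0$, by the case of equality in Jensen's inequality.
\end{proof}

\begin{remark}
If a finite subgroup of $O(n+1)$ preserves $\Lambda$ and the weights $m$, the same proof works in the space of invariant functions. For the vertices of a regular polygon with equal weights, we obtain an analogue of the families of constant mean curvature surfaces in \cite{GB}.
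\end{remark}

\section{Proof of Theorem \ref{oneend}}

In this section we work in flat coordinates with $y_k=\infty$, so that $z_k=(0,1/\e)$ and $X_k=-x$. The role of Lemma \ref{bubble} is now played by a lower bound for the force on $z_k$.

\begin{lemma}\label{far}
For each compact $D_0\subset D$ there is $c_0=c_0(n,s,D_0)>0$ with the following property. Let $Z\subset\BB$ consist of a point $z_*=(0,R)$, $R\geq1/c_0$, and of points with $|z|\leq c_0$. Let $w$ solve \eqref{source} with $\lambda=A^{p-1}$, and be adapted to $Z$. Assume that $\zeta_0(w)=(1,\beta)$, where
\begin{equation}\label{admissible}
(A,A\beta)\in D_0,\qquad\text{or}\qquad \beta=0,\ \ 0\leq A\leq\tfrac12 .
\end{equation}
Then $F_{z_*}(-x)\geq c_0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $c_0\to0$. We may assume that $A$ and $\beta$ converge. By Lemma \ref{compact}, a subsequence converges to a radial function $w$, and the forces converge to $\Po(w;1-\eta,-x)=\Po(w;\eta,x)$, where $\eta$ is a cutoff around the origin. So this number is not positive.

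If the limit of $A$ is zero, this contradicts \eqref{neck}. If not, $Aw$ is a radial solution of \eqref{main} with $\zeta_0(Aw)\in D$. It is not a bubble, so it is singular at $0$ or at $\infty$. Its invariants at these two points are both equal to $A^2\Po(w;\eta,x)$, and we contradict Proposition \ref{positive}.
\end{proof}

\begin{proof}[\textbf{Conclusion of the Proof of Theorem \ref{oneend}}]
We may assume that $D_0$ is path connected and contains $(\frac12,0)$.

\medskip
{\bf Step 1:} The problem with sources.

Choose $T_0$ large, and fix $T\geq T_0$ and then $\e$ small. After a dilation by $e^{-T}$, the set $Z_\e$ is as in Lemma \ref{far}. Moreover, the second component of $\zeta_T(U_j)$ is negative for $j<k$ and positive for $j=k$. Indeed, near $|x|=e^T$ these functions are close to multiples of $|x|^{-2a}$ and of $1$, respectively.

Take a path $(A(\tau),\beta(\tau))$ which starts at $(0,0)$ and satisfies \eqref{admissible}. For $w\in C^1(\Sph^n)$ define
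\[
\mathcal T_\tau w=A^{p-1}G(w^p)+c\sum_{j<k}\frac{m_j}{\kappa_j(w)}\,U_j+q_kU_k,
\]
where $(c,q_k)$ solves the linear system $\zeta_T(\mathcal T_\tau w)=(1,\beta)$. By the signs above, this system has a unique solution. The domain is given by $w>0$, $\kappa_j(w)>0$ for $j<k$, and $c,q_k>0$. Fixed points solve \eqref{source} with $F_j(X_j)=cm_j$ for $j<k$. By Lemma \ref{far}, they satisfy
\begin{equation}\label{lower}
q_k\kappa_k(w)\geq c_0 .
\end{equation}

As in Proposition \ref{degree}, any sequence of fixed points has a convergent subsequence, and the limit satisfies \eqref{lower}. So $q_k>0$, and \eqref{kappa} gives $\kappa_j(w)>0$ for $j<k$. Also $c>0$, since otherwise $z_k$ would be the only active point and $\kappa_k(w)=0$. Hence the set of fixed points is compact.

At $(A,\beta)=(0,0)$ the conditions $c,q_k>0$ hold automatically, and the domain is convex. The map takes values in
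\[
\Big\{w=\sum_jq_jU_j:\ q_j\geq0,\ \zeta_T(w)=(1,0)\Big\}.
\]
This set is compact and convex. It is contained in the domain, because all its elements have $q_k>0$. So the index is $1$, and the continuation theorem applies.

\medskip
{\bf Step 2:} Proof of (i) and (ii).

Take a compact part of the path on which $A>0$, and let $\e\to0$. By Lemma \ref{compact} we obtain a continuum of solutions $u=\lim Aw$ of \eqref{main} over that part, with
\[
\zeta_T(u)=(A,A\beta),\qquad h_k(u)\geq c_0A^2,\qquad h_j(u)=c'm_j\ \ (j<k),
\]
where $c'\geq0$. If $c'=0$, then $u$ is regular at $x_1,\dots,x_{k-1}$ by Proposition \ref{positive}, and \eqref{balance} gives $h_k(u)=0$, a contradiction. So $u\in\mathcal N$. Since the path can end at any point of $D_0$, this proves (i).

For (ii) take $D_0=\{(\frac12,0)\}$, so that $c_0$ depends only on $n$ and $s$. Consider the continuum over $\beta=0$, $A_0\leq A\leq\frac12$. At one end $h_k\geq c_0/4$. At the other end $u\to0$, and hence $h_k\to0$, as $A_0\to0$, by Lemma \ref{compact}. By connectedness, (ii) holds with $h_*=c_0/4$.

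\medskip
{\bf Step 3:} Proof of (iii).

Let $s=1$, and let $D_0$ contain the phase curve of $u_F$. On this curve $E$ has a constant value $E_F<0$. By (i), for all large $T$ there is $u_T\in\mathcal N$ with $\zeta_T(u_T)=\zeta_T(u_F)$.

By Lemma \ref{estimates}, applied at infinity, $u_T$ differs from its spherical mean by a factor $1+O(|x|^{-1})$, and $\zeta_t(u_T)$ is bounded. Both bounds are uniform in $T$. Averaging \eqref{classical} over spheres, we get
\[
\bar v''=a^2\bar v-a(a+1)\bar v^p+R(t),\qquad |R(t)|\leq Ce^{-t}\quad\text{for }t\geq t_0 .
\]
In particular $|\frac d{dt}E(\zeta_t(u_T))|\leq Ce^{-t}$. So there is $t_1$, independent of $T$, such that $\zeta_t(u_T)$ stays in the compact set $D'=D\cap\{E\leq E_F/2\}$ for $t_1\leq t\leq T$.

Let $\varphi_t$ be the flow of the equation with $R=0$. The set $D'$ consists of a nondegenerate center and of periodic orbits, whose periods are bounded above and away from zero. The monodromy matrix of such an orbit has determinant $1$ and fixes the tangent vector. So it has the form $\mathrm{Id}+N$, with $N^2=0$ and $N$ uniformly bounded. It follows that $|D\varphi_t|\leq C(1+|t|)$ on $D'$.

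Differentiating $\varphi_{t-\tau}(\zeta_\tau(u_T))$ with respect to $\tau$ and integrating over $[t,T]$, we find
\[
|\zeta_t(u_T)-\zeta_t(u_F)|\leq C\int_t^T(1+\tau-t)\,e^{-\tau}\,d\tau\leq Ce^{-t},\qquad t_1\leq t\leq T .
\]
By Lemma \ref{compact}, $u_T$ converges along a sequence $T\to\infty$ to a solution $u=u_F(1+O(|x|^{-1}))$, with $h_j(u)=c'm_j$ for $j<k$. This solution is singular at infinity, so $h_k(u)>0$. As in Step 2 we deduce that $c'>0$, that is, $u\in\mathcal N$.
\end{proof}

\end{document}
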